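\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{mdframed}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calC}{\mathcal{C}}

\title{Breaking the $n^k$ Barrier for Weighted Minimum $k$-Cut\\ via $(\min,+)$ Matrix Multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a deterministic algorithm that, for every fixed $k$, finds a minimum $k$-cut of an $n$-vertex graph with polynomially bounded integer weights in time $n^{0.9988k+O(1)}$. The degree of the polynomial may depend on $k$. The previous exponent for weighted graphs was $k$, up to an additive constant, through the analysis of the Karger--Stein algorithm by Gupta, Harris, Lee, and Li. An exponent $(1-\Omega(1))k$ was known for simple unweighted graphs.

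We show that an optimal $k$-cut can either be assembled by dynamic programming over much lighter cuts, or be read off a minimum-weight triangle on three short lists of candidates. We find this triangle with the subcubic $(\min,+)$ product of Saha and Ye. The reduction loses nothing in the coefficient of $k$: a $(\min,+)$ product in time $N^\tau$, for any $\tau\in(8/3,3]$, gives Minimum $k$-Cut in time $n^{\tau k/3+O(1)}$. This matches the best known bound for Max-Weight Clique, which reduces to Minimum $k$-Cut.
\end{abstract}

\section{Introduction}

In the Minimum $k$-Cut problem we are given an edge-weighted graph on $n$ vertices, and we must partition the vertices into $k$ nonempty parts so that the edges between different parts have the least possible weight. Goldschmidt and Hochbaum \cite{GH94} showed that this takes polynomial time for every fixed $k$. The exponent was lowered to $2k-O(1)$ by random contraction \cite{KS96}, and later deterministically by tree packing \cite{Tho08,CQX20}. A sequence of papers \cite{GLL18,GLL19,GLL20} led to the theorem of Gupta, Harris, Lee, and Li \cite{GHLL22} that random contraction solves the problem in time $n^k(\log n)^{O(k^2)}$. For simple unweighted graphs, He and Li \cite{HL22} obtained the exponent $(1-\Omega(1))k$.

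For weighted graphs there were two reasons to expect that the coefficient of $k$ was final. A cycle has $\binom nk$ minimum $k$-cuts, so an algorithm that lists them all cannot be faster. Moreover, Max-Weight $(k-1)$-Clique reduces to Minimum $k$-Cut \cite{DEF03,GLL18}, and it was conjectured to need $n^{k-1-o(1)}$ time. The truly subcubic APSP algorithm presented by Alman and Vassilevska Williams \cite{AV26} refuted this conjecture. Since the reduction goes from cliques to cuts, the refutation does not itself give an algorithm for Minimum $k$-Cut. Our first result supplies one.

\begin{theorem}\label{thm:main}
For all fixed $k$ and $C$, a minimum $k$-cut of an $n$-vertex graph with weights in $\{1,\dots,n^C\}$ can be found deterministically in time $O(n^{0.9988k+O(1)})$. The $O(1)$ in the exponent is independent of both $k$ and $C$.
\end{theorem}

It matters that $C$ may grow with $k$, since the clique instances that were believed hard have weights $n^{\Theta(k)}$. The fastest known algorithm for Max-Weight $k$-Clique folds the clique into a triangle \cite{NP85,AV26}, and takes time $n^{\tau k/3+O(1)}$ when a $(\min,+)$ product takes time $N^\tau$. We obtain the same bound for Minimum $k$-Cut (Theorem~\ref{thm:general}). A smaller coefficient of $k$ would therefore give a faster algorithm for weighted cliques.

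Our algorithm has phases resembling those used by Saha and Ye \cite{SY26}: approximate the answer, confine the witness to a sparse set of candidates, and search that set. The last phase has to compare sums of very large weights, which ordinary fast matrix multiplication cannot do efficiently. Saha and Ye reduce such sums modulo small primes and use the thin matrix product of \cite{AV26} to rule out whole blocks of candidates at once. We use their result in the following form.

\begin{theorem}[\cite{SY26}]\label{thm:sy}
For $N\times N$ integer matrices with entries of absolute value $N^{O(1)}$, the $(\min,+)$ product takes $O(N^{2.9964})$ deterministic time.
\end{theorem}

The obvious way to apply Theorem~\ref{thm:sy} fails. Scale the weights so that the optimum is about $k$. There are then at most about $n^\beta$ partitions of weight $\beta$. If we divide the optimal parts into three groups and list the candidates for each group, then every edge between two groups is paid for twice. This can cost far more than a subcubic product saves.

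We avoid the loss by distinguishing two cases. If no part touches more than $8/9$ of the cut weight, the parts can be added one at a time so that only about $8/9$ of the weight has to be remembered, and dynamic programming suffices. Otherwise the cut is nearly a star. Most leaves of the star then have boundary less than $2$, and there are only $O(n)$ such sets \cite{GHLL22}. We show that a leaf of this kind has only $O(1)$ candidates once the unknown part of its boundary is slightly below $1$. An accounting argument then forms three groups with no double payment.

Several ingredients come from earlier work. Separating an enumerated piece of the cut from a piece found by matrix multiplication is the approach of He and Li \cite{HL22}, where the second piece consists of single vertices. Venn diagram arguments for small cuts appear in \cite{GLL19}, and our counting lemma is a variant of the contraction analysis in \cite{GLL20,GHLL22}.

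Our second result concerns small weights, where the same reduction saves much more. It covers unweighted multigraphs, and for simple graphs it gives an explicit saving in the theorem of \cite{HL22}.

\begin{theorem}\label{thm:small}
For all fixed $\eta>0$ and $k$, a minimum $k$-cut of an $n$-vertex graph with weights in $\{1,\dots,U\}$ can be found deterministically in time $\tilde O(U\cdot n^{(8/9+\eta)k+O_\eta(1)})$.
\end{theorem}

\paragraph{Limitations.}
The additive constants in our exponents are large, and we claim no improvement for small $k$. For large $k$, Theorem~\ref{thm:main} improves on every exponent of the form $k-O(1)$. This includes the deterministic exponent $k-1$ that we recall from a recent announcement by Vaughn, which we have not been able to confirm. For small weights, $8/9$ does not match the coefficient $\omega/3$ of unweighted $k$-Clique, and we leave this gap open.

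\paragraph{Statement on AI Usage.}
This paper, including its proofs, was produced by an AI model. The proofs have not been machine-checked.

\section{Preliminaries}

Let $G=(V,E)$ have at most $n$ vertices and positive edge weights $w$. For disjoint $S,T\subseteq V$, let $w(S,T)$ be the weight of the edges between them. A \emph{cut} is a set $\emptyset\ne S\subsetneq V$. Its boundary $\delta(S)$ is the set of edges leaving $S$, and its weight is $d(S)=w(\delta(S))$. The weight of a partition of $V$ is the weight of the edges between different parts, and a \emph{$k$-cut} is a partition into $k$ nonempty parts. We write $\lambda$ for the minimum weight of a $k$-cut and $\sigma$ for the minimum weight of a cut.

The $(\min,+)$ product is $(X*Y)[i,j]=\min_\ell (X[i,\ell]+Y[\ell,j])$, and $\omega$ is the matrix multiplication exponent. The notation $O_k(\cdot)$ hides factors that depend on $k$. An $O(1)$ in an exponent never depends on $k$. Logarithms are base $2$, except for $\ln$. We need two known bounds.

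\begin{theorem}[Extremal bound, \cite{GHLL22}]\label{thm:ghll}
A connected graph has $O_k(n)$ cuts of weight less than $2\lambda/k$.
\end{theorem}

\begin{theorem}[Packing bound, \cite{Hau95}]\label{thm:packing}
Let $\pi$ be a probability measure on a finite set, let $0<\varepsilon<1$, and let $\mathcal S$ be a family of subsets of VC dimension at most $k$. If $\pi(S\triangle S')>\varepsilon$ for all distinct $S,S'\in\mathcal S$, then $|\mathcal S|\le O(1/\varepsilon)^k$.
\end{theorem}

\section{Faster Minimum \texorpdfstring{$k$}{k}-Cut}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:sy} and the next theorem, with $\tau=2.9964$ and $R$ constant.

\begin{theorem}\label{thm:general}
Fix $\tau\in(8/3,3]$. Suppose that for every $N\ge n$, the $(\min,+)$ product of $N\times N$ matrices with entries in $\{0,\dots,w(E)+1\}$ can be computed in time $RN^\tau$, where $R\ge1$. Then a minimum $k$-cut of the integer-weighted graph $G$ can be found in time $O_k(R\,n^{\tau k/3+O(1)})$, where the $O(1)$ depends only on $\tau$. The reduction is deterministic.
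\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $k_0\ge7$ be a sufficiently large constant depending on $\tau$. For $k<k_0$, the algorithm of \cite{GH94} takes time $n^{O(1)}$. From now on $k\ge k_0$, and we put $\theta=1-1/k$.

\paragraph{Step 1: Reduction to Flat Cuts via Approximation.}
We first arrange that the optimum is about $k$ and that no two parts are joined by much weight.

\begin{definition}
A $k$-cut is \emph{flat} if $w(P,P')\le\sigma$ for all distinct parts $P,P'$.
\end{definition}

\begin{lemma}[Reduction to Flat Cuts]\label{lem:reduction}
Suppose that for every $k\ge k_0$ there is a procedure with the following behavior on connected graphs with $\lambda\ge k$, whose weights may have been rescaled. It runs in time $T(k)$, and it outputs a $k$-cut or nothing. If $\lambda<k+1$ and some minimum $k$-cut is flat, it outputs a minimum $k$-cut. Then Minimum $k$-Cut can be solved in time $O_k(n^{O(1)}+\max_{k_0\le j\le k}T(j))$.
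\end{lemma}

The proof of Lemma~\ref{lem:reduction} is deferred until after the main argument, which constructs the procedure. We thus assume that $G$ is connected and $\lambda\ge k$. When proving that the output is optimal, we also assume $\lambda<k+1$ and fix a flat minimum $k$-cut $\mathcal P$. Its parts satisfy $\sum_P d(P)=2\lambda$, so $\sigma\le2\lambda/k\le3$.

\paragraph{Step 2: Finding Sparse Lists of Candidates.}
We use two sources of candidates: cuts whose boundary is mostly known, and partitions of small weight.

\begin{definition}
A cut $S$ is \emph{light} if $d(S)<2$. It is \emph{cheap} for an edge set $F$ if it is light and $w(\delta(S)\setminus F)\le\theta$.
\end{definition}

Since $\lambda\ge k$, Theorem~\ref{thm:ghll} shows that there are $O_k(n)$ light cuts.

\begin{lemma}[Few Cheap Cuts]\label{lem:cheap}
If $w(F)\le4k$, then only $O_k(1)$ cuts are cheap for $F$.
\end{lemma}

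\begin{proof}[Proof of Lemma~\ref{lem:cheap}]
We first show that the light cuts have VC dimension less than $k$. Suppose they shatter $k$ vertices. Label these vertices by distinct strings of $\lceil\log k\rceil$ bits. For each bit position, choose a light cut whose labeled vertices are exactly those with a $1$ there. The Venn diagram of these cuts is a partition with at least $k$ parts and weight less than $2\lceil\log k\rceil\le k$. Merging parts gives a $k$-cut of weight less than $\lambda$, a contradiction.

Let $\pi(v)$ be the weight of the edges of $F$ at $v$, so that $\pi(V)\le8k$. Take a maximal family of cheap cuts in which $\pi(S\triangle S')>1/k$ for all distinct members, and call its members representatives. By Theorem~\ref{thm:packing}, applied to $\pi/\pi(V)$, there are $O_k(1)$ representatives. (If $\pi(V)=0$ there is at most one.) Assign each cheap cut $S$ to a representative $S_0$ with $\pi(S\triangle S_0)\le1/k$. Every edge of $\delta(S)\setminus\delta(S_0)$ has an endpoint in $S\triangle S_0$. Counting the edges outside $F$ and inside $F$ separately gives
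\[
 w(\delta(S)\setminus\delta(S_0))\le\theta+1/k=1.
\]

Suppose more than $2^k$ cuts are assigned to $S_0$, and start from the partition $\{S_0,V\setminus S_0\}$. As long as there are fewer than $k$ parts, some assigned cut $S$ is not a union of parts. Split one part into two along $S$. The newly cut edges lie in $\delta(S)\setminus\delta(S_0)$, so they weigh at most $1$. After $k-2$ splits we have a $k$-cut of weight less than $2+(k-2)\le\lambda$, again a contradiction.
\end{proof}

\begin{lemma}[Listing Partitions]\label{lem:list}
For $0\le\beta\le2k$, there are $O_k(n^{\beta+3})$ partitions of $V$ with at most $k$ parts and weight at most $\beta$. They can be listed deterministically in time $O_k(n^{\beta+O(1)})$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:list}]
The count comes from a random experiment, which the algorithm never runs. Give every edge $e$ an independent exponential clock of rate $w(e)$, and contract $e$ when its clock rings. At time $t^*=(\ln n)/\theta$, give each component an independent uniform label from $\{1,\dots,k\}$, and output the partition into nonempty label classes. It suffices to show that each partition in the statement is output with probability $\Omega_k(n^{-\beta-3})$.

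Fix such a partition, and let $J$ be its set of cut edges. No clock of $J$ rings by time $t^*$ with probability at least $n^{-\beta/\theta}\ge n^{-\beta-3}$. Condition on this event, which leaves the other clocks unchanged. For $t\le t^*$, let $K(t)$ be the number of components and let $L(t)$ be the number of components $S$ with $d(S)<2$. Components merge at rate
\[
 \tfrac12\sum_{\text{components }S}d(S)-w(J)\ \ge\ K(t)-L(t)-2k.
\]
A cut $S$ is a component at time $t$ with probability at most $e^{-t\,w(\delta(S)\setminus J)}$. This is at most $e^{-\theta t}$ for every light cut that is not cheap for $J$. By Theorem~\ref{thm:ghll} and Lemma~\ref{lem:cheap}, we get $\mathbb E[L(t)]=O_k(1+ne^{-\theta t})$. Hence $f(t)=\mathbb E[K(t)]$ satisfies
\[
 f'(t)\le-f(t)+c+cne^{-\theta t}
\]
for some $c=O_k(1)$. Multiplying by $e^t$ and integrating gives $f(t)\le ne^{-t}+c+kcne^{-\theta t}$. Thus $f(t^*)\le c':=1+c+kc$. By Markov's inequality, at most $2c'$ components remain with probability at least $1/2$. Each of them lies inside one part of the fixed partition, so the labels then produce that partition with probability at least $k^{-2c'}$. This proves the count.

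For the listing, recall that the vertex sets of any graph whose boundary weight is at most a given bound can be listed in polynomial time per set \cite{VY92}. One decides the vertices one at a time, and tests by a minimum $s$--$t$ cut whether the current decisions extend to such a set. Start from the ordered partition $(V)$. Given an ordered partition with fewer than $k$ parts, list the cuts of the graph induced by its last part that fit the remaining budget, split the last part along each of them, and recurse. Every node of this recursion is a different ordered partition of weight at most $\beta$, and all such partitions with at most $k$ parts are reached. There are $k!\cdot O_k(n^{\beta+3})$ nodes.
\end{proof}

In particular, the light cuts can be listed in time $O_k(n^{O(1)})$. We now combine the two lemmas.

\begin{definition}
A \emph{family} is a sequence of pairwise disjoint cuts. A family $(S_1,\dots,S_{h+q})$ has \emph{type} $(h,q,\beta,a)$ if
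\begin{enumerate}
 \item $S_1,\dots,S_h$ and the complement of their union form an $(h+1)$-cut of weight at most $\beta$;
 \item every $S_i$ with $i>h$ is light, and all but at most $a$ of these are cheap for $\delta(S_1)\cup\dots\cup\delta(S_{i-1})$.
\end{enumerate}
\end{definition}

\begin{claim}\label{clm:families}
If $h+q<k$ and $\beta\le2k$, there are $O_k(n^{\beta+a+3})$ families of type $(h,q,\beta,a)$. They can be listed in time $O_k(n^{\beta+a+O(1)})$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:families}]
List the first $h$ sets by Lemma~\ref{lem:list}. Then append one set at a time, trying every light cut and discarding any sequence that violates the definition. The union of the boundaries always weighs at most $\beta+2q\le4k$. Each step therefore has $O_k(1)$ cheap choices and $O_k(n)$ other choices, and at most $a$ steps make a choice of the second kind. This bounds the number of partial sequences as well as complete ones.
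\end{proof}

\paragraph{Step 3: Cuts Without a Dominant Part.}
Call a part $P$ of $\mathcal P$ \emph{dominant} if $d(P)>8\lambda/9$. For an ordered $k$-cut $(P_1,\dots,P_k)$, define its \emph{width} as the maximum over $i$ of the weight of the partition
\[
 (P_1\cup\dots\cup P_{i-1},\ \ P_i,\ \ P_{i+1}\cup\dots\cup P_k).
\]

\begin{mdframed}
{\bf Search Cuts of Small Width.}
\begin{enumerate}
 \item List all ordered partitions $(S,P,T)$ of $V$ of weight at most $\tau k/3$, where $P\neq\emptyset$ and $S,T$ may be empty.
 \item For each of them, create an arc from the node $S$ to the node $S\cup P$, of length $w(P,T)$.
 \item Find a shortest path with exactly $k$ arcs from $\emptyset$ to $V$. If there is one, return its $k$ sets $P$.
\end{enumerate}
\end{mdframed}

Paths with $k$ arcs from $\emptyset$ to $V$ correspond to ordered $k$-cuts of width at most $\tau k/3$. The length of a path is the weight of its $k$-cut, since each cut edge is counted at the earlier of its two parts. By Lemma~\ref{lem:list}, the search takes time $O_k(n^{\tau k/3+O(1)})$. The next lemma shows that it finds an optimum if $\mathcal P$ has no dominant part.

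\begin{lemma}\label{lem:order}
If $\mathcal P$ has no dominant part, then some ordering of $\mathcal P$ has width at most $\tau k/3$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:order}]
Let $\eta=\tau/3-8/9>0$. Call a part $P$ \emph{big} if $d(P)>k^{2/3}$, and \emph{small} otherwise. There are $O(k^{1/3})$ big parts. By flatness, the edges between big parts weigh $O(k^{2/3})$ in total. We set these edges aside and consider only the other cut edges.

The \emph{load} of a set of big parts is the weight of its edges to small parts. We divide the big parts into a left and a right group, each of load at most $8\lambda/9$. If one big part has load at least $\lambda/9$, it forms the left group alone. Otherwise, add big parts to the left group until its load reaches $\lambda/9$ or none remain. All other big parts go to the right. The bounds hold because no part is dominant and the total load is at most $\lambda$.

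Place the left group at $0$, the right group at $1$, and each small part at an independent uniform point of $[0,1]$. The \emph{span} of an edge is the closed interval between the positions of its two parts. Fix $0<p\le1/2$. The span contains $p$ with probability $1-p$ for an edge at the left group, $p$ for an edge at the right group, and $2p(1-p)$ for an edge between small parts. Since $p\le2p(1-p)\le1-p$, the expected weight of the edges whose span contains $p$ is at most
\[
 \tfrac89\lambda(1-p)+\tfrac19\lambda\cdot2p(1-p)\le\tfrac89\lambda.
\]
By symmetry the same bound holds for $1/2\le p<1$.

Divide $[0,1]$ into $\lceil8/\eta\rceil$ closed intervals of equal length. For such an interval $I$, let $X_I$ be the weight of the edges whose span meets $I$. Such an edge either spans the midpoint of $I$ or has a small part positioned in $I$. Hence $\mathbb E[X_I]\le(8/9+\eta/4)\lambda$. The contributions of two edges are independent unless the edges share a small part, so
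\[
 \operatorname{Var}[X_I]\le\sum_{P\text{ small}}d(P)^2\le2\lambda k^{2/3}.
\]
By Chebyshev's inequality, $X_I>\mathbb E[X_I]+\eta k/4$ has probability $O(\eta^{-2}k^{-1/3})$. For $k\ge k_0$, some placement avoids this event for every $I$.

Order the parts by their positions in this placement, breaking ties arbitrarily. An edge that counts toward the width at $P_i$ and was not set aside has a span containing the position of $P_i$. The width is therefore at most
\[
 (8/9+\eta/4)(k+1)+\eta k/4+O(k^{2/3})\le\tau k/3. \qedhere
\]
\end{proof}

\paragraph{Step 4: Cuts With a Dominant Part.}
Suppose now that $\mathcal P$ has a dominant part $P_0$, and call the other $k-1$ parts \emph{leaves}. We say that nonnegative integers $(h,q,\beta,a,m)$ are \emph{admissible} if $h+q+m=k-1$ and the number $b=\beta+a$ satisfies
\begin{equation}\label{eq:admissible}
 b\ge\frac m2\qquad\text{and}\qquad b+\frac{\tau-1}2\,m\le\frac{\tau k}3+5.
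\end{equation}
Up to an additive constant, the left side of the second inequality is the exponent of a triangle search on lists of sizes $n^b$, $n^{m/2}$, and $n^{m/2}$.

\begin{lemma}[Sparse Certificate]\label{lem:certificate}
There is an admissible tuple $(h,q,\beta,a,m)$ such that $h+q$ of the leaves, suitably ordered, form a family of type $(h,q,\beta,a)$, and the other $m$ leaves are light.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:certificate}]
For a set $A$ of leaves, let $s(A)$ be the weight between $A$ and $P_0$, and let $e(A)$ be the weight between distinct leaves of $A$. Let $L$ be the set of light leaves, let $H$ be the set of the other leaves, and put $h=|H|$. We first show that the light leaves carry most of the weight.

\begin{claim}\label{clm:light}
$s(L)\ge2k/3-2$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:light}]
Let $y=\lambda-d(P_0)<\lambda/9$ be the total weight between leaves. Every leaf $P$ satisfies $w(P,P_0)\le\sigma\le d(P)$.

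If $\sigma\le1$, each leaf in $H$ has weight at most $1$ to $P_0$, and hence weight at least $1$ to other leaves. Thus $s(H)\le h\le2y$.

If $\sigma>1$, summing $d(P)$ over the leaves gives $\lambda+y\ge2h+\sigma(k-1-h)$. Subtracting $k-1$ and using $\lambda<k+1$ yields
\[
 y+2\ge h+(\sigma-1)(k-1-h).
\]
In particular $h\le y+2\le(k-1)/2$, so $k-1-h\ge h$. It follows that $s(H)\le\sigma h\le y+2$.

In both cases $s(L)=\lambda-y-s(H)\ge\lambda-3y-2\ge2k/3-2$.
\end{proof}

For $A\subseteq L$ define $g(A)=s(A)+e(A)-\theta|A|$. Let $M$ be a largest set among the maximizers of $g$, and note that $g(M)\ge g(\emptyset)=0$. Put $Q=L\setminus M$, $m=|M|$, and $q=|Q|$. Our family will consist of the leaves of $H$ followed by those of $Q$.

For $P\in Q$, let $u(P)$ be the weight from $P$ to $P_0$ and to the leaves of $M$. Given an ordering of $Q$, let $\nu(P)$ be $u(P)$ plus the weight from $P$ to later leaves of $Q$. This is exactly the weight of the edges of $\delta(P)$ that lie in no earlier boundary of the family. So $P$ is cheap at its position if and only if $\nu(P)\le\theta$.

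\begin{claim}\label{clm:quarter}
For some ordering of $Q$, the sum of $u(P)$ over the cheap leaves $P\in Q$ is at least $s(Q)/4$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{clm:quarter}]
Number the leaves of $Q$ as $P_1,\dots,P_q$ so that $u_i:=u(P_i)$ is nonincreasing. Put $t_i=\theta-u_i$ and $r_i=w(P_i,P_1\cup\dots\cup P_{i-1})$. By the choice of $M$, every nonempty $A\subseteq Q$ satisfies
\[
 0>g(M\cup A)-g(M)=e(A)-\sum_{P_i\in A}t_i.
\]
Singletons give $t_i>0$, and prefixes give $\sum_{i\le j}(r_i-t_i)\le0$ for all $j$. The numbers $\gamma_i=u_i/t_i$ are nonnegative and nonincreasing. Setting $\gamma_{q+1}=0$ and summing by parts,
\begin{equation}\label{eq:abel}
 \sum_i\frac{u_ir_i}{t_i}-\sum_iu_i=\sum_j(\gamma_j-\gamma_{j+1})\sum_{i\le j}(r_i-t_i)\le0.
\end{equation}

Mark each leaf of $Q$ independently with probability $1/2$. Put the unmarked leaves first, and then the marked leaves in decreasing order of index. If $P_i$ is marked, then $\nu(P_i)-u_i$ is its weight to the marked leaves of smaller index, which has expectation $r_i/2$. By Markov's inequality, $P_i$ is marked and cheap with probability at least $\frac12\bigl(1-\frac{r_i}{2t_i}\bigr)$. By \eqref{eq:abel}, the expected sum of $u_i$ over the cheap leaves is at least
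\[
 \frac12\sum_iu_i-\frac14\sum_i\frac{u_ir_i}{t_i}\ \ge\ \frac14\sum_iu_i\ \ge\ \frac{s(Q)}4. \qedhere
\]
\end{proof}

Fix this ordering, and let $a$ be the number of leaves of $Q$ that are not cheap. Let $W$ be the weight of $\bigcup_{P\in H}\delta(P)$, and put $\beta=\lceil W\rceil$ and $b=\beta+a$. The family has type $(h,q,\beta,a)$. It remains to establish \eqref{eq:admissible}.

Put $Z=g(M)+s(Q)/4\ge0$. Each cut edge of $\mathcal P$ touches $H$, or touches $Q$ but not $H$, or touches neither. Therefore
\[
 \lambda=W+\sum_{P\in Q}\nu(P)+s(M)+e(M)\ \ge\ W+\theta(a+m)+Z.
\]
Here we used $\nu(P)>\theta$ for the $a$ leaves that are not cheap, and $\nu(P)\ge u(P)$ with Claim~\ref{clm:quarter} for the others. Since $\theta(a+m)\ge a+m-1$, $\beta\le W+1$, and $\lambda<k+1$, we obtain
\begin{equation}\label{eq:first}
 b+m\le k+3-Z\le k+3.
\end{equation}
On the other hand, Claim~\ref{clm:light} gives
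\[
 m+4Z\ \ge\ \theta m+g(M)+s(Q)\ \ge\ s(L)\ \ge\ 2k/3-2.
\]
Together with the first inequality in \eqref{eq:first}, this yields
\begin{equation}\label{eq:second}
 b+\tfrac34m\le k+3-\tfrac14(m+4Z)\le\tfrac56k+4.
\end{equation}

Suppose $b\ge m/2$. The convex combination of \eqref{eq:first} and \eqref{eq:second} with coefficients $2\tau-5$ and $6-2\tau$ gives $b+\frac{\tau-1}2m\le\tau k/3+4$, so the tuple is admissible.

Suppose instead that $b<m/2$. Move leaves from $M$ to the end of the family one at a time, each time increasing $q$ and $a$ by one and decreasing $m$ by one. This preserves the value of $b+m$, and the family always has type $(h,q,\beta,a)$. Stop as soon as $b\ge m/2$. Then $b-m/2<3/2$, and so
\[
 b+\frac{\tau-1}2\,m=\frac\tau3(b+m)+\Bigl(1-\frac\tau3\Bigr)\Bigl(b-\frac m2\Bigr)\le\frac{\tau k}3+5. \qedhere
\]
\end{proof}

We now search for this certificate with $(\min,+)$ products. For a family $A$, let $V_A$ be the union of its sets, and let $c(A)$ be the weight of the union of their boundaries. For two families define
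\[
 D[A,B]=\begin{cases}c(A)-w(V_A,V_B)&\text{if }V_A\cap V_B=\emptyset,\\ w(E)+1&\text{otherwise.}\end{cases}
\]
In this definition we use the original integer weights, before rescaling. All values lie in $\{0,\dots,w(E)+1\}$.

\begin{mdframed}
{\bf Search Cuts With a Dominant Part.} For each admissible tuple $(h,q,\beta,a,m)$ and each vertex $z$:
\begin{enumerate}
 \item Let $\calA$ be the list of families of type $(h,q,\beta,a)$. Let $\calB$ and $\calC$ be the lists of families of $\lfloor m/2\rfloor$ and $\lceil m/2\rceil$ light cuts, respectively. Delete every family that covers $z$.
 \item Find $(A,B,C)\in\calA\times\calB\times\calC$ minimizing $D[A,B]+D[B,C]+D[C,A]$.
 \item If the minimum exists and is at most $w(E)$, record the partition formed by the sets of $A,B,C$ and the set of uncovered vertices.
\end{enumerate}
Return the lightest recorded partition, if there is one.
\end{mdframed}

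We first check correctness. A triple of value at most $w(E)$ has pairwise disjoint $V_A,V_B,V_C$. It contains $k-1$ sets, none of which contains $z$, so the recorded partition is a $k$-cut. For any disjoint triple, a cut edge is counted twice in $c(A)+c(B)+c(C)$ if it joins two of $V_A,V_B,V_C$, and once otherwise. Hence the value of the triple equals the weight of its $k$-cut. By Lemma~\ref{lem:certificate}, the leaves of $\mathcal P$ form one of the triples for some admissible tuple and any $z\in P_0$. The search therefore returns a minimum $k$-cut.

For the running time, there are $O_k(n)$ choices of the tuple and $z$. Fix one. By \eqref{eq:admissible} we have $\beta\le k+5\le2k$, so Claim~\ref{clm:families} gives $|\calA|=O_k(n^{b+3})$. Choose $N=\Theta_k(n^{m/2+1})$ with $N\ge\max(n,|\calB|,|\calC|)$. Since $b\ge m/2$, we can divide $\calA$ into $O_k(n^{b-m/2+2})$ blocks of size at most $N$.

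For each block $\calA'$, build the matrices $D[\calA',\calB]$ and $D[\calB,\calC]$, pad them to size $N\times N$ with the value $w(E)+1$, and compute their $(\min,+)$ product. Adding $D[C,A]$ to entry $(A,C)$ identifies the best pair, and a scan of $\calB$ completes the triple. A block takes time $RN^\tau+O_k(N^2n^{O(1)})$. By \eqref{eq:admissible}, the total time is
\[
 O_k\bigl(R\,n^{\,b-m/2+\tau m/2+O(1)}\bigr)=O_k\bigl(R\,n^{\tau k/3+O(1)}\bigr).
\]

\paragraph{Putting it Together.}
Run the searches of Steps 3 and 4 and return the lighter result. Their running times rely only on $\lambda\ge k$, and they output only $k$-cuts. If $\lambda<k+1$ and $\mathcal P$ is a flat minimum $k$-cut, then Step 4 finds an optimum when $\mathcal P$ has a dominant part, and Step 3 finds one otherwise. Lemma~\ref{lem:reduction} completes the proof.
\end{proof}

It remains to prove the reduction from Step 1.

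\begin{proof}[Proof of Lemma~\ref{lem:reduction}]
We recurse on $k$, using \cite{GH94} when $k<k_0$. If $G$ has at least $k$ components, return a $k$-cut of weight zero. Otherwise $\lambda>0$. Compute a cut $S$ of minimum weight $\sigma$.

We claim that every minimum $k$-cut is flat or refines $\{S,V\setminus S\}$. Suppose one of its parts $P^*$ meets both $S$ and $V\setminus S$, and let $P,P'$ be any two distinct parts. Merge $P$ and $P'$, and then split the part containing $P^*$ along $S$. The result is a $k$-cut of weight at most $\lambda-w(P,P')+\sigma$. Hence $w(P,P')\le\sigma$, as claimed.

For each feasible $1\le j<k$, recursively find a minimum $j$-cut of $G[S]$ and a minimum $(k-j)$-cut of $G[V\setminus S]$, and record their union. If some minimum $k$-cut refines $\{S,V\setminus S\}$, this records an optimum. If $G$ is disconnected, a flat $k$-cut would have weight zero, so we may return the best recorded cut.

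Now let $G$ be connected. Compute a value $\lambda'$ with $\lambda\le\lambda'\le2\lambda$ by the polynomial-time approximation algorithm of \cite{SV95}. For $i=0,1,\dots$, put $\mu_i=(1+1/k)^i\lambda'/(2k)$, run the procedure with weights $w/\mu_i$, and record its output. Stop as soon as some recorded $k$-cut has original weight less than $(k+1)\mu_i$, and return the best recorded cut.

Let $i^*=O(k)$ be the last index with $k\mu_{i^*}\le\lambda$. For $i<i^*$ we have $(k+1)\mu_i=k\mu_{i+1}\le\lambda$, so the loop does not stop. At $i^*$ the rescaled optimum lies in $[k,k+1)$. By the claim, either the recursion or this call has recorded a minimum $k$-cut, so the loop stops here with an optimum. In particular, every call has rescaled optimum at least $k$ and takes time at most $T(k)$. The recursion has at most $3^k$ nodes, which gives the stated bound.
\end{proof}

\subsection{Small Weights and Real Weights}

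\begin{proof}[Proof of Theorem~\ref{thm:small}]
We may assume $\eta\le1/9$. The matrix entries in Theorem~\ref{thm:general} are at most $n^2U+1$. For such matrices the $(\min,+)$ product takes time $\tilde O(n^2U)\cdot N^{\omega+o(1)}$ \cite{AGM97}. Since $\omega<8/3$, Theorem~\ref{thm:general} applies with $\tau=8/3+3\eta$ and $R=\tilde O(n^2U)$.
\end{proof}

Other algorithms for the $(\min,+)$ product can be substituted in the same way. The exponent $2.9945$ of Majdoddin \cite{Maj26} lowers the coefficient in Theorem~\ref{thm:main} to $0.9982$. Outside the matrix products, our reduction never uses that the weights are integers. The Las Vegas algorithm of \cite{AV26} for real matrices, which takes $O(N^{2.998})$ expected time, therefore solves Minimum $k$-Cut with arbitrary positive real weights in $O_k(n^{0.9994k+O(1)})$ expected time on a real RAM.

\begin{thebibliography}{GHLL22}

\bibitem[AGM97]{AGM97}
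N.~Alon, Z.~Galil, and O.~Margalit. On the exponent of the all pairs shortest path problem. \emph{Journal of Computer and System Sciences}, 1997.

\bibitem[AV26]{AV26}
J.~Alman and V.~Vassilevska Williams. Truly subquadratic 3SUM and truly subcubic APSP via triangles in sparse lopsided graphs. arXiv:2610.06783, 2026.

\bibitem[CQX20]{CQX20}
C.~Chekuri, K.~Quanrud, and C.~Xu. LP relaxation and tree packing for minimum $k$-cut. \emph{SIAM Journal on Discrete Mathematics}, 2020.

\bibitem[DEF$^+$03]{DEF03}
R.~Downey, V.~Estivill-Castro, M.~Fellows, E.~Prieto, and F.~Rosamond. Cutting up is hard to do: the parameterised complexity of $k$-cut and related problems. \emph{Electronic Notes in Theoretical Computer Science}, 2003.

\bibitem[GH94]{GH94}
O.~Goldschmidt and D.~Hochbaum. A polynomial algorithm for the $k$-cut problem for fixed $k$. \emph{Mathematics of Operations Research}, 1994.

\bibitem[GHLL22]{GHLL22}
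A.~Gupta, D.~G. Harris, E.~Lee, and J.~Li. Optimal bounds for the $k$-cut problem. \emph{Journal of the ACM}, 69(1), 2022.

\bibitem[GLL18]{GLL18}
A.~Gupta, E.~Lee, and J.~Li. Faster exact and approximate algorithms for $k$-cut. In \emph{FOCS}, 2018.

\bibitem[GLL19]{GLL19}
A.~Gupta, E.~Lee, and J.~Li. The number of minimum $k$-cuts: improving the Karger--Stein bound. In \emph{STOC}, 2019.

\bibitem[GLL20]{GLL20}
A.~Gupta, E.~Lee, and J.~Li. The Karger--Stein algorithm is optimal for $k$-cut. In \emph{STOC}, 2020.

\bibitem[Hau95]{Hau95}
D.~Haussler. Sphere packing numbers for subsets of the Boolean $n$-cube with bounded Vapnik--Chervonenkis dimension. \emph{Journal of Combinatorial Theory, Series A}, 1995.

\bibitem[HL22]{HL22}
Z.~He and J.~Li. Breaking the $n^k$ barrier for minimum $k$-cut on simple graphs. In \emph{STOC}, 2022.

\bibitem[KS96]{KS96}
D.~Karger and C.~Stein. A new approach to the minimum cut problem. \emph{Journal of the ACM}, 1996.

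\bibitem[Maj26]{Maj26}
R.~Majdoddin. Thin matrix products up to $D\le N^{0.172}$ and lossless reductions for 3SUM, Exact Triangle and APSP, with 3SUM over abelian groups and a dichotomy for coordinatewise problems. arXiv:2610.17420, 2026.

\bibitem[NP85]{NP85}
J.~Ne\v{s}et\v{r}il and S.~Poljak. On the complexity of the subgraph problem. \emph{Commentationes Mathematicae Universitatis Carolinae}, 1985.

\bibitem[SV95]{SV95}
H.~Saran and V.~Vazirani. Finding $k$ cuts within twice the optimal. \emph{SIAM Journal on Computing}, 1995.

\bibitem[SY26]{SY26}
B.~Saha and C.~Ye. Simple, faster $(\min,+)$ matrix multiplication and APSP. arXiv preprint, October 2026.

\bibitem[Tho08]{Tho08}
M.~Thorup. Minimum $k$-way cuts via deterministic greedy tree packing. In \emph{STOC}, 2008.

\bibitem[VY92]{VY92}
V.~Vazirani and M.~Yannakakis. Suboptimal cuts: their enumeration, weight and number. In \emph{ICALP}, 1992.

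\end{thebibliography}

\end{document}
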